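\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ee}{\varepsilon}
\newcommand{\dint}{\,\mathrm{d}}
\newcommand{\ds}{d_{\mathrm{stat}}}
\newcommand{\dc}{d_{\mathrm{comp}}}

\begin{document}

\title{Minimax Rates in Polynomial Time for \\ Nonlinear Multi-Index Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study regression functions $g\circ\Phi$ on $[0,1]^d$, where $\Phi$ is an unknown map onto $s$ nonlinear features, with H\"older smoothness $\alpha>1$ and a Jacobian of full rank, and $g$ is an unknown link of smoothness $\beta$. The minimax rate for this model is attained by global minimization over deep neural networks, for which no efficient algorithm is known. We construct an estimator that runs in time polynomial in the sample size and attains the minimax rate in the interior of the cube, up to a logarithmic factor, for all fixed $d$, $s$ and $\alpha$ as soon as $\beta\ge2$. The link need not be monotone or identifiable, the design density is unknown, and the noise needs only a finite variance. For rougher links the rate of the estimator contains an additional term. Assuming the partite hypergraphic planted clique conjecture, we show that this term is necessary over an explicit range of parameters, and in particular that the threshold $\beta=2$ cannot be lowered. Finally, we prove that every honest oblique forest suffers from the curse of dimensionality on this model, even when its splits are chosen with knowledge of the regression function.
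\end{abstract}

\section{Introduction}

Much of the success of random forests \cite{Breiman} and neural networks is attributed to their ability to find a few features that govern the response. For forests, the sharpest theory concerns the Mondrian process and its oblique generalizations, which are minimax optimal over H\"older classes \cite{MGS,OT}. O'Reilly \cite{OReilly} showed that oblique Mondrian forests attain the $s$-dimensional rate on multi-index models $f(x)=g(Bx)$, $B\in\RR^{s\times d}$, if they are supplied with accurate split directions. That paper ends with two problems. One is to find complete algorithms that are efficient and provably attain such rates. The other is to understand low-dimensional structure that is local or nonlinear, which ridge functions cannot describe.

For linear features there has been much progress on the first problem; see the survey \cite{BrunaHsu}, the forest algorithm of \cite{TrIM}, and the recent work \cite{DKM} on log-concave designs. The two problems meet in the \emph{nonlinear multi-index model}
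\[
f(x)=g(\Phi(x)),\qquad \Phi:[0,1]^d\to\RR^s,
\]
where the relevant feature subspace, the row space of $D\Phi(x)$, changes with $x$. If $\Phi$ has smoothness $\alpha$ and $g$ has smoothness $\beta\ge1$, the minimax quadratic risk is, up to logarithms,
\begin{equation}\label{e:minimax}
n^{-\frac{2\beta}{2\beta+s}}+n^{-\frac{2\alpha}{2\alpha+d}}.
\end{equation}
This rate is attained by model selection over very large families \cite{BaraudBirge} and by least squares over deep networks \cite{SH,KL}. The model is the two-layer case of the composition classes on which the statistical theory of deep learning is largely built. None of these estimators is known to be computable in polynomial time.

Tractable methods have either given slower rates or needed more structure. For $s=1$, Juditsky, Lepski and Tsybakov \cite{JLT} fit a separate model near each point. Their estimators, constructed for smoothness at most two, are optimal in the supremum norm, but for that loss the dimension $1$ in the first term of \eqref{e:minimax} becomes $1+(d-1)/\alpha$. The methods of \cite{KKN,WuMaggioni} scale well with $d$, but take $\Phi$ to be a projection onto a curve and use a form of monotonicity of $g$. See also \cite{Loyal,SaidiK} for methods based on locally estimated directions.

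Our main result is that \eqref{e:minimax} is attainable in polynomial time whenever $\beta\ge2$ and $D\Phi$ has full rank. More generally, for every $\beta>0$ we attain the rate $n^{-2\beta/(2\beta+D)}\log^3n$, where
\begin{equation}\label{e:D}
D=\max\{\ds,\dc\},\qquad
\ds=\max\Big\{s,\frac{(\beta\vee1)d}{\alpha}\Big\},\qquad
\dc=\frac d\alpha+\frac s2\Big(1-\frac1\alpha\Big)
\end{equation}
(see Theorem \ref{t:main} and Corollary \ref{c:minimax}). The minimax rate corresponds to $\ds$, and $\dc\le\ds$ when $\beta\ge2$. We then show that $\dc$ is a computational barrier, assuming a planted clique conjecture of Brennan and Bresler \cite{BB}. In particular, for each $1\le\beta<2$ there are $d$ and $\alpha$ for which no polynomial-time method, including any method of training a network, attains \eqref{e:minimax} (see Theorem \ref{t:hard} and Corollary \ref{c:sharp}). Our last result is unconditional. The effective dimension of an honest oblique forest on this model is at least $(d+s)/2$, however smooth the features are (see Theorem \ref{t:forest}).

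The estimator rests on two observations. First, on a small cube $\Phi$ is close to one of polynomially many polynomials, and each candidate yields a noisy vector of $m$ wavelet coefficients of $g$. Searching over joint choices for all cubes would take exponential time. However, the squared distance between two such vectors can be estimated with an error of order $\sqrt m$ times the noise variance, whereas estimating either vector costs $m$. Cubes can therefore be matched in pairs and then averaged. Second, when $g$ is smooth, its fine wavelet coefficients are less sensitive to errors in $\Phi$ than $g$ itself. They can be matched on much larger cubes than those needed for prediction. Letting the size of the cube depend on the wavelet scale is what removes the gap at $\beta\ge2$.

Several ingredients are borrowed. Averaging similar patches is the principle of non-local means \cite{BCM} and of neighborhood smoothing \cite{ZLZ}. Local models for composite functions come from \cite{JLT}, and wavelets in warped coordinates from \cite{LPM}. We also use minimum distance selection \cite{DL} and a doubly robust correction \cite{RRZ}. The lower bound follows the line of reductions begun in \cite{BR,MaWu} and extended to hypergraphs in \cite{ZhangXia,BB}.

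\subsection{Outline}

Section \ref{sec:background} collects background. Section \ref{sec:setting} describes the model and the estimator, and Section \ref{sec:rates} gives its convergence rates. Section \ref{sec:hard} presents the computational lower bound, and Section \ref{sec:forest} the lower bound for forests. Section \ref{sec:conclusion} discusses limitations. The upper bounds are proved in Section \ref{sec:proofs} and the lower bounds in the Appendix.

\section{Background}\label{sec:background}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_E$ for the norm of $L^2(E)$, and $\sigma_s$ for the $s$-th largest singular value. We split $x\in\RR^d$ as $(x',x'')\in\RR^s\times\RR^{d-s}$.

\subsection{H\"older Classes and Wavelets}

For $\gamma>0$ let $k$ be the largest integer less than $\gamma$. The norm $\|\cdot\|_{\mathcal C^\gamma}$ is the maximum of the supremum norms of the partial derivatives of order at most $k$ and the $(\gamma-k)$-H\"older constants of those of order $k$. For vector-valued maps we take the maximum over components.

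Fix a tensor product basis of Daubechies wavelets on $\RR^s$ that are $\mathcal C^1$, compactly supported, and orthogonal to polynomials of degree at most $\alpha\vee\beta$ \cite{Daub}. Let $\varphi$ be the scaling function. A wavelet of scale $t=2^{-j}$ is written $\psi_b(u)=\psi((u-u_b)/t)$, where $u_b\in t\ZZ^s$ and $\psi$ is one of the mother wavelets. Put $c_b(G)=t^{-s}\int G\psi_b$. By Taylor's theorem,
\begin{equation}\label{e:coef}
|c_b(G)|\le Ct^\gamma\|G\|_{\mathcal C^\gamma},\qquad \gamma\le\alpha\vee\beta,
\end{equation}
where the norm may be taken over a box containing the support of $\psi_b$. For $g\in\mathcal C^\beta$ and every dyadic $\ell\le1$, we have the uniformly convergent expansion
\begin{equation}\label{e:expansion}
g=\sum_{k\in\ZZ^s}a_k\varphi(\cdot/\ell-k)+\sum_{t\le\ell}\ \sum_{b\text{ of scale }t}c_b(g)\psi_b,\qquad |a_k|\le C\|g\|_\infty.
\end{equation}

\subsection{Medians of Independent Estimates}

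Suppose $k$ independent unbiased estimates each have variance at most $v$. By the inequalities of Chebyshev and Hoeffding, their median is within $2\sqrt v$ of the target with probability at least $1-e^{-k/8}$. Taking $k=\lceil C\log n\rceil$ controls polynomially many targets simultaneously with probability at least $1-1/n$.

\subsection{Planted Cliques in Hypergraphs}

Algorithms may be randomized and, as is customary for Gaussian reductions, use real arithmetic. An estimator runs in \emph{polynomial time} if it can be computed, and evaluated at a point, in time $n^{O(1)}$. The exponent may depend on the fixed parameters of the model, including $d$.

Divide $N$ vertices into $k$ known blocks of equal size. Under the null hypothesis, each set of $q$ vertices is a hyperedge independently with probability $1/2$. Under the planted hypothesis, we also choose one vertex uniformly from each block and add all hyperedges among the chosen vertices. The following is the $k$-partite hypergraphic planted clique conjecture of \cite[Section 2]{BB}. It is assumed only in Section \ref{sec:hard}.

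\begin{conjecture}\label{conj}
Fix $q\ge3$. Along any sequence with $N\to\infty$ and $k=o(\sqrt N)$, no polynomial-time test distinguishes these hypotheses with both error probabilities tending to zero.
\end{conjecture}

\section{Regression Setting and the Matching Estimator}\label{sec:setting}

Fix integers $1\le s<d$ and numbers $\alpha>1$, $\beta>0$, $L\ge2$ and $\rho\in(0,1/2)$. Constants $c,C$ depend only on these parameters and may change from line to line. Write $\Omega=[0,1]^d$ and $\Omega_\rho=[\rho,1-\rho]^d$.

We observe $n$ independent copies of $(X,Y)$, where $Y=f(X)+\ee$ and $|f|\le L$. The input $X$ has an unknown $L$-Lipschitz density $p$ on $\Omega$ with $1/L\le p\le L$. The noise satisfies $\EE[\ee|X]=0$ and $\EE[\ee^2|X]\le\sigma^2$, where $1\le\sigma^2\le\sqrt n$. The estimator may use $\sigma$ and the fixed parameters. As in \cite{JLT} and in the results of \cite{OReilly} for smooth links, the risk is measured away from the boundary:
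\[
\mathcal R(\hat f,f)=\EE\|\hat f-f\|_{\Omega_\rho}^2 .
\]

\begin{definition}
The class $\FF$ consists of the functions $g\circ\Phi$, with $g:\RR^s\to\RR$ and $\Phi:\Omega\to\RR^s$, such that
\[
\|g\|_{\mathcal C^\beta}\le L,\qquad \|\Phi\|_{\mathcal C^\alpha}\le L,\qquad \sigma_s(D\Phi(x))\ge1/L\quad\text{for all }x\in\Omega.
\]
\end{definition}

The last condition is the analogue of $\operatorname{rank}B=s$. Nothing beyond smoothness is assumed about $g$.

\subsection{Construction}

We first describe the estimator for data of the following kind. Section \ref{sec:proof-main} converts regression data to this form.

\begin{definition}
A \emph{weighted sample} for $F\in L^2(\Omega)$ consists of $n$ independent copies of a pair $(X,Z)$ such that, for all $\phi\in L^2(\Omega)$,
\[
\EE[Z\phi(X)]=\int_\Omega F\phi,\qquad \EE[Z^2\phi(X)^2]\le C\sigma^2\|\phi\|_\Omega^2 .
\]
\end{definition}

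Thus a sample average of $Z\phi(X)$ estimates $\int F\phi$. Split the sample into three equal parts, and fix $\rho'\in[0,\rho)$; constants may now also depend on $\rho'$. We may assume that $n$ is large, since otherwise the estimator $0$ satisfies our bounds. The construction uses a large constant $A$ and a small constant $c_0$, which are fixed in Section \ref{sec:proofs}.

\paragraph{Scales.} Put
\begin{equation}\label{e:h}
h=(\sigma^2/n)^{1/(2\beta+D)},\qquad \delta=h^\beta,\qquad\text{so that}\qquad \frac{\sigma^2}{n}h^{-D}=\delta^2 .
\end{equation}
Let $\ell$ be the largest power of two with $\ell^\alpha\le h^{\beta\vee1}$. Let $\mathcal T$ be the possibly empty set of powers of two in $[h,\ell]$. For $t\in\mathcal T$, let $\lambda_t$ be the largest power of two with
\begin{equation}\label{e:lambda}
\lambda_t^\alpha\le h\,(h/t)^{(\beta-1)_+}.
\end{equation}
Then $t\le\ell\le\lambda_t\le h^{1/\alpha}$.

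\paragraph{Local features.} Let $Q$ be a dyadic cube with center $x_Q$ and side $\lambda$. For a map $\Psi$ into $\RR^s$, let $[\Psi]_Q$ be the polynomial map of degree less than $\alpha$ whose derivatives at $x_Q$ are obtained by rounding each $\partial^\gamma\Psi(x_Q)$ to the lattice $\lambda^{\alpha-|\gamma|}\ZZ^s$. Let $\mathcal P(Q)$ be the set of such rounded polynomials $P$ whose derivatives at $x_Q$ have entries in $[-2L,2L]$ and which satisfy $\sigma_s(DP(x_Q))\ge1/(2L)$. This set has polynomial size.

\paragraph{Step 1: probes.} Fix $t\in\mathcal T$ and write $\lambda=\lambda_t$. For $w\in\lambda\ZZ^s$, let $\mathcal B_w$ index the wavelets of scale $t$ with $|u_b-w|\le A\lambda$. Consider a triple $v=(Q,P,w)$, where $Q$ is a dyadic cube of side $\lambda$, $P\in\mathcal P(Q)$, and $|P(x_Q)-w|\le A\lambda$. Let the rows of $V$ be an orthonormal basis of $\ker DP(x_Q)$, and put
\[
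T(x)=\big(P(x),V(x-x_Q)\big).
\]
By the inverse function theorem, $T$ is a diffeomorphism on a ball of constant radius around $x_Q$, its image contains a ball of constant radius around $T(x_Q)$, and the derivatives of $T$ and $T^{-1}$ of each fixed order are bounded by constants. For $b\in\mathcal B_w$ define, on this ball,
\begin{equation}\label{e:probe}
\phi_{v,b}(x)=t^{-s}\lambda^{s-d}\,\psi_b(P(x))\,1\{V(x-x_Q)\in[0,\lambda]^{d-s}\}\,|\det DT(x)|,
\end{equation}
and extend by zero. These functions are supported in the ball $Q^*=B(x_Q,A_1\lambda)$, for a constant $A_1$ depending on $A$. We call $v$ a \emph{probe} if $Q^*\subseteq\Omega_{\rho'}$, and put
\[
\theta_v=\Big(\int F\phi_{v,b}\Big)_{b\in\mathcal B_w}.
\]
If $F=g\circ P$, then $\theta_v$ is exactly the vector $c_w=(c_b(g))_{b\in\mathcal B_w}$.

\paragraph{Step 2: matching.} Divide the first part of the sample into $\lceil C\log n\rceil$ pairs of equal blocks. For probes $a$ and $v$ with the same $t$ and $w$, estimate $\theta_a-\theta_v$ on each block, take the inner product of the two estimates in each pair, and let $\hat\Delta(a,v)$ be the median of these products.

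Put $J=\lceil c_0\lambda^{s-d}\rceil$. For each probe $a$, choose $J$ probes $v_1,\dots,v_J$ with the same $t$ and $w$ and with distinct cubes, so as to minimize $\sum_j\hat\Delta(a,v_j)$. This amounts to taking the best probe in each cube and keeping the best $J$ cubes. Let $\hat c^{\,a}$ be the estimate of $J^{-1}\sum_j\theta_{v_j}$ from the second part of the sample, with entries truncated at a constant that bounds all $|c_b(g)|$. If fewer than $J$ cubes are available, put $\hat c^{\,a}=0$.

\paragraph{Step 3: selection.} Let $I$ be a dyadic cube of side $\ell$ that meets $\Omega_\rho$, and let $P\in\mathcal P(I)$. For $t\in\mathcal T$ define the \emph{anchor}
\[
a(I,P,t)=(Q,[P]_Q,w),
\]
where $Q\supseteq I$ has side $\lambda_t$ and $w$ is the point of $\lambda_t\ZZ^s$ nearest to $[P]_Q(x_Q)$. The \emph{candidates} on $I$ are the functions
\begin{equation}\label{e:candidate}
u=\Big(\sum_k\tilde a_k\varphi(\cdot/\ell-k)+\sum_{t\in\mathcal T}\sum_b\hat c_b^{\,a(I,P,t)}\psi_b\Big)\circ P,
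\end{equation}
with $P\in\mathcal P(I)$ and $\tilde a_k\in\delta\ZZ\cap[-C,C]$. Undefined coefficients are zero. Only a bounded number of indices $k$ matter on $P(I)$, so there are polynomially many candidates.

For each pair of candidates, form $\phi=(u-u')1_I/\max\{\|u-u'\|_I,1/n\}$. Let $\hat\Lambda(\phi)$ be the median of $\lceil C\log n\rceil$ block estimates of $\int F\phi$ from the third part of the sample. On $I$, the estimator $\hat F$ is a candidate minimizing
\[
S(u)=\max_\phi\Big|\hat\Lambda(\phi)-\int u\phi\Big|,
\]
truncated to $[-L,L]$.

All three steps take polynomial time. The integrals in Step 3 involve functions of $d$ variables with polynomially bounded Lipschitz constants, so quadrature evaluates them to any inverse polynomial accuracy. We ignore this error.

\subsection{Risk Bound for Weighted Samples}

\begin{prop}\label{p:core}
Given a weighted sample for any $F\in L^2(\Omega)$, the estimator above satisfies, for every $f^*\in\FF$,
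\[
\EE\|\hat F-f^*\|^2_{\Omega_\rho}\le C\log^2n\,\|F-f^*\|^2_{\Omega_{\rho'}}+C\delta^2\log^3n .
\]
\end{prop}

The function $F$ need not belong to $\FF$. This robustness lets us treat the unknown design density as a perturbation and remove its effect by iteration.

\section{Convergence Rates for Nonlinear Multi-Index Models}\label{sec:rates}

Our main result is an oracle inequality in the regression setting of Section \ref{sec:setting}.

\begin{theorem}\label{t:main}
Let $D$ be as in \eqref{e:D}. There is a polynomial-time estimator $\hat f_n$ such that
\[
\mathcal R(\hat f_n,f)\le C\log^2n\,\inf_{f^*\in\FF}\|f-f^*\|_\Omega^2+C\Big(\frac{\sigma^2}n\Big)^{\frac{2\beta}{2\beta+D}}\log^3n .
\]
\end{theorem}

\begin{corollary}\label{c:minimax}
Suppose $\beta\ge2$, or more generally that $\beta\ge1$ and $\dc\le\ds$. Then
\[
\sup_{f\in\FF}\mathcal R(\hat f_n,f)\le C\bigg[\Big(\frac{\sigma^2}n\Big)^{\frac{2\beta}{2\beta+s}}+\Big(\frac{\sigma^2}n\Big)^{\frac{2\alpha}{2\alpha+d}}\bigg]\log^3n .
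\]
Up to the factor $C\log^3n$, this is the minimax risk over $\FF$ among all estimators, efficient or not.
\end{corollary}

The first term is the cost of estimating $g$ when $\Phi$ is known, and the second is the cost of estimating $\Phi$ when $g$ is known. For $\beta\ge2$, efficient joint estimation therefore costs only logarithmically more than the two separate problems. If also $\alpha\ge\beta d/s$, the rate is the $s$-dimensional one.

\section{Lower Bounds for Polynomial-Time Estimators}\label{sec:hard}

When $\beta<2$ it can happen that $\dc>\ds$. The next result shows that the resulting loss is not specific to our estimator. In this section $X$ is uniform on $\Omega$ and the noise is independent $N(0,\sigma^2)$, with $\sigma^2=n^\kappa$ for a fixed $\kappa\in[0,1/2]$.

\begin{theorem}\label{t:hard}
Assume Conjecture \ref{conj}. Suppose that
\[
\alpha\ge1+\frac d{d-s}\qquad\text{and}\qquad\kappa\ge\frac12-\frac\beta\dc .
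\]
Then for every polynomial-time estimator $\hat f$ and every $\epsilon>0$, there are infinitely many $n$ with
\[
\sup_{f\in\FF}\mathcal R(\hat f,f)\ge n^{-\epsilon}\Big(\frac{\sigma^2}n\Big)^{\frac{2\beta}{2\beta+\dc}} .
\]
\end{theorem}

The value $\kappa=1/2$ is always allowed, which rules out any better bound that is uniform in $\sigma$, as that of Theorem \ref{t:main} is. Constant noise, $\kappa=0$, is allowed whenever $\dc\le2\beta$.

\begin{corollary}\label{c:sharp}
Assume Conjecture \ref{conj}.
\begin{itemize}
\item[(i)] Suppose $\beta\ge3/2$ or $\alpha\ge1+d/(d-s)$, and let $\kappa\ge1/2-\beta/\dc$. Then no polynomial-time estimator attains a larger exponent than $2\beta/(2\beta+D)$ uniformly over $\FF$.
\item[(ii)] If $\beta\ge3/2$ and $s\le2$, the same conclusion holds with $\sigma=1$, for all $d$ and $\alpha$.
\item[(iii)] For every $\beta\in[1,2)$ there are $d$ and $\alpha$ such that, with $s=1$ and $\sigma=1$, every polynomial-time estimator misses the minimax rate by a power of $n$.
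\end{itemize}
\end{corollary}

Together with Corollary \ref{c:minimax}, part (iii) shows that two derivatives of the link are exactly what is needed for the minimax rate to be efficiently attainable for all $d$, $s$ and $\alpha$.

\section{Suboptimality of Oblique Forests for Nonlinear Features}\label{sec:forest}

The matching estimator averages along curved level sets. We now show that hyperplane splits cannot substitute for this. Consider forests in which each tree partitions $\Omega$ into finitely many convex cells and predicts the mean label in the cell, or zero if the cell is empty. Call the forest \emph{honest} if its partitions are independent of the sample used for these means. The partitions may depend on other data, on each other, and on $f$. Oblique Mondrian forests with any choice of directions independent of that sample are examples.

\begin{theorem}\label{t:forest}
Let $X$ be uniform and the noise independent $N(0,\sigma^2)$. For all large $n$ there is $f\in\FF$ such that every honest forest, with any number of trees, satisfies
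\[
\mathcal R(\hat f,f)\ge c\,(\sigma^2/n)^{\frac{2\beta}{2\beta+(d+s)/2}} .
\]
If the cells are axis-aligned boxes, the same holds with $d$ in place of $(d+s)/2$, for some $f\in\FF$ with linear features.
\end{theorem}

The second statement complements the lower bound of \cite{OReilly}, which concerns a single weighted Mondrian tree.

\begin{example}
Let $s=1$ and $\sigma=1$. The table lists the exponent $\gamma$ in the rate $n^{-\gamma}$. Only the optimality of the entry $3/5$ relies on Conjecture \ref{conj}.
\begin{center}
\begin{tabular}{c|cccc}
$(d,\alpha,\beta)$ & minimax & polynomial time & oblique forests & axis-aligned forests\\ \hline
$(10,20,2)$ & $4/5$ & $4/5$ & $\le 8/19$ & $\le 2/7$\\
$(3,3,1)$ & $2/3$ & $3/5$ & $\le 1/2$ & $\le 2/5$
\end{tabular}
\end{center}
\end{example}

\section{Conclusion}\label{sec:conclusion}

Smooth nonlinear features of full rank can be learned at the minimax rate in polynomial time once the link has two derivatives. Below that threshold a computational barrier appears, and the same estimator meets it throughout the range of Corollary \ref{c:sharp}.

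The results have several limitations. The degree of the polynomial running time grows with $d$, $s$ and $\alpha$, so the estimator is not a practical method in high dimension. The upper bound uses the rank condition on $D\Phi$ and excludes a neighborhood of the boundary. Finally, when $\dc>\ds$, we have not determined the best exponent in two cases: when $\beta<3/2$ and $\alpha<1+d/(d-s)$, and when the noise is constant and $\dc>2\beta$.

\section{Selected Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{p:core}}

Fix $f^*=g\circ\Phi\in\FF$. For the next three lemmas fix $t\in\mathcal T$, and write $\lambda=\lambda_t$ and $m=(\lambda/t)^s$, so that $|\mathcal B_w|\le Cm$. Put $E_Q=\|F-f^*\|^2_{Q^*}$. The balls $Q^*$ have bounded overlap, so summing over cubes that carry a probe gives
\begin{equation}\label{e:overlap}
\sum_QE_Q\le C\|F-f^*\|^2_{\Omega_{\rho'}}.
\end{equation}

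Call a rounded polynomial $P$ \emph{accurate} for $Q$ if
\[
|\partial^\gamma(P-\Phi)(x_Q)|\le A_0\lambda^{\alpha-|\gamma|}\qquad\text{for all }|\gamma|<\alpha .
\]
We fix $A_0$ so that $[\Phi]_Q$ is accurate, and so is $[[\Phi]_I]_Q$ for every $I\subseteq Q$ of side $\ell$. This is possible by Taylor's theorem, because the rounding on $I$ changes $\partial^\gamma$ at $x_Q$ by at most
\[
C\sum_{|\gamma|\le j<\alpha}\ell^{\alpha-j}\lambda^{j-|\gamma|}\le C\lambda^{\alpha-|\gamma|}.
\]
Each cube has at most $C$ accurate polynomials. They satisfy $|P-\Phi|\le C\lambda^\alpha$ on $Q^*$, and since $\alpha>1$ they belong to $\mathcal P(Q)$ for large $n$. A probe is accurate if its polynomial is.

\begin{lemma}\label{l:probe}
Every probe $v=(Q,P,w)$ satisfies
\begin{equation}\label{e:bessel}
\Big\|\sum_bz_b\phi_{v,b}\Big\|_\Omega^2\le Cm\lambda^{-d}|z|^2\qquad\text{for all }z\in\RR^{\mathcal B_w}.
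\end{equation}
If $v$ is accurate, then $|\theta_v-c_w|^2\le Cm(\delta^2+\lambda^{-d}E_Q)$.
\end{lemma}

\begin{proof}
Change variables by $T$ in \eqref{e:probe}. The Jacobian is bounded and the $\psi_b$ are orthogonal with squared norm $t^s$. Hence the left side of \eqref{e:bessel} is at most $Ct^{-s}\lambda^{s-d}|z|^2=Cm\lambda^{-d}|z|^2$. By duality,
\[
\sum_b\Big(\int(F-f^*)\phi_{v,b}\Big)^2\le Cm\lambda^{-d}E_Q .
\]
It remains to show that $|\int f^*\phi_{v,b}-c_b(g)|\le C\delta$ for each $b$.

For $y\in[0,\lambda]^{d-s}$ put $\Psi_y(u)=\Phi(T^{-1}(u,y))$. The same change of variables gives
\[
\int f^*\phi_{v,b}-c_b(g)=\lambda^{s-d}\int_{[0,\lambda]^{d-s}}c_b(g\circ\Psi_y-g)\dint y .
\]
On the support box of $\psi_b$ we have $\|\Psi_y\|_{\mathcal C^\alpha}\le C$. Since $P(T^{-1}(u,y))=u$, we also have $|\Psi_y(u)-u|\le C\lambda^\alpha\le Ch\le Ct$ there. If $\beta\le1$, then $|g\circ\Psi_y-g|\le Ch^\beta$ and we are done.

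If $\beta>1$, write $g=g_0+g_1$, where $g_0$ is the Taylor polynomial of $g$ at $u_b$ of degree less than $\beta$. Within distance $Ct$ of $u_b$ we have $|\nabla g_1|\le Ct^{\beta-1}$. Therefore, by \eqref{e:lambda},
\[
|g_1\circ\Psi_y-g_1|\le Ct^{\beta-1}\lambda^\alpha\le C\delta .
\]
The polynomial $g_0$ has bounded coefficients, so $g_0\circ\Psi_y-g_0$ has bounded $\mathcal C^\alpha$ norm. By \eqref{e:coef}, its wavelet coefficient is at most $Ct^\alpha\le C\ell^\alpha\le C\delta$.
\end{proof}

Call a dyadic cube of side $\lambda$ a \emph{target} if it meets $\Omega_\rho$.

\begin{lemma}\label{l:level}
If $c_0$ is small enough, the following hold for large $n$.
\begin{itemize}
\item[(i)] For every target $Q$, $u\in\RR^s$ and $r>0$, we have $\mathrm{vol}\{x\in Q:|\Phi(x)-u|\le r\}\le Cr^s\lambda^{d-s}$.
\item[(ii)] For every target $Q$ there is a set $\mathcal G(Q)$ of $J$ dyadic cubes $\tilde Q$ of side $\lambda$ that meet the level set $\{\Phi=\Phi(x_Q)\}$ and satisfy $\tilde Q^*\subseteq\Omega_{\rho'}$.
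\item[(iii)] Each cube belongs to $\mathcal G(Q)$ for at most $CJ$ targets $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_0$ be the center of a target, and let the rows of $V$ be an orthonormal basis of $\ker D\Phi(x_0)$. The derivative $D\Phi$ has a fixed modulus of continuity and $\sigma_s(D\Phi)\ge1/L$. By the inverse function theorem there is a constant $r_1\le(\rho-\rho')/4$ such that the chart $x\mapsto(\Phi(x),V(x-x_0))$ is bi-Lipschitz on $B(x_0,r_1)$ with uniform constants, and its image contains the ball of radius $cr_1$ around the image of $x_0$.

Computing volumes in this chart gives (i). The part of the level set through $x_0$ inside $B(x_0,r_1)$ projects under $V$ onto a set containing a $(d-s)$-dimensional ball of radius $cr_1$. It therefore meets at least $c\lambda^{s-d}$ cubes, which gives (ii).

If $\tilde Q\in\mathcal G(Q)$, then $|\Phi-\Phi(x_{\tilde Q})|\le C\lambda$ on $Q$. A bounded number of charts cover all targets, so the union of these cubes $Q$ has volume at most $C\lambda^s$. There are thus at most $C\lambda^{s-d}\le CJ$ of them.
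\end{proof}

A \emph{true anchor} is a triple $(Q,P,w)$ in which $Q$ is a target, $P$ is accurate for $Q$, and $w$ is the lattice point nearest to $P(x_Q)$. Each target has at most $C$ true anchors. We now fix $A$ so large that, for every true anchor:
\begin{itemize}
\item the anchor itself and the triples $(\tilde Q,[\Phi]_{\tilde Q},w)$, $\tilde Q\in\mathcal G(Q)$, are probes;
\item $\mathcal B_w$ contains every wavelet of scale $t$ whose support meets $[\Phi]_I(I)$ for some $I\subseteq Q$.
\end{itemize}
This is possible because the distances to $w$ involved are at most $C\lambda$, with $C$ independent of $A$.

\begin{lemma}\label{l:match}
There is an event $\mathcal E$ of probability at least $1-1/n$, determined by the first part of the sample and common to all $t$, such that every true anchor $a=(Q,P,w)$ satisfies
\[
\frac{\lambda^d}m\,\EE\big[|\hat c^{\,a}-c_w|^21_{\mathcal E}\big]\le C\bigg(\lambda^d\delta^2+E_Q+\frac1J\sum_{\tilde Q\in\mathcal G(Q)}E_{\tilde Q}+\frac{\sigma^2\log n}n\Big(\sqrt m+\frac mJ\Big)\bigg).
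\]
\end{lemma}

\begin{proof}
Put $\nu=\sigma^2m\lambda^{-d}\log n/n$. By \eqref{e:bessel}, a block estimate of $\eta=\theta_a-\theta_v$ equals $\eta+\xi$, where $\xi$ is centered with covariance at most $C\nu$ times the identity. For an independent copy $\xi'$, the product $\langle\eta+\xi,\eta+\xi'\rangle$ has mean $|\eta|^2$ and variance at most $C(\nu|\eta|^2+m\nu^2)$. There are polynomially many pairs of probes. Hence, on an event $\mathcal E$ as stated, all pairs satisfy
\[
\big|\hat\Delta(a,v)-|\theta_a-\theta_v|^2\big|\le C\big(\sqrt\nu\,|\theta_a-\theta_v|+\nu\sqrt m\big)\le\tfrac12|\theta_a-\theta_v|^2+C\nu\sqrt m .
\]
The accurate probes $\tilde v=(\tilde Q,[\Phi]_{\tilde Q},w)$, $\tilde Q\in\mathcal G(Q)$, are an admissible choice in Step 2. Write $\bar\theta=J^{-1}\sum_j\theta_{v_j}$ for the mean over the probes actually chosen. On $\mathcal E$, convexity and the minimality of the choice give
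\[
|\bar\theta-\theta_a|^2\le\frac1J\sum_j|\theta_{v_j}-\theta_a|^2\le\frac3J\sum_{\tilde v}|\theta_{\tilde v}-\theta_a|^2+C\nu\sqrt m .
\]
Applying Lemma \ref{l:probe} to $a$ and to each $\tilde v$ yields
\[
|\bar\theta-c_w|^2\le Cm\delta^2+Cm\lambda^{-d}\Big(E_Q+\frac1J\sum_{\tilde Q\in\mathcal G(Q)}E_{\tilde Q}\Big)+C\nu\sqrt m .
\]
The chosen probes have distinct cubes, so their supports have bounded overlap. By \eqref{e:bessel}, $\|J^{-1}\sum_j\phi_{v_j,b}\|_\Omega^2\le Cm\lambda^{-d}/J$ for each $b$. Given the first part of the sample, the estimate of $\bar\theta$ from the second part therefore has mean squared error at most $Cm\nu/J$. Truncation only decreases the distance to $c_w$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:core}]
Let $\Gamma_t$ be the sum of $(\lambda^d/m)|\hat c^{\,a}-c_w|^2$ over the true anchors of scale $t$. There are at most $C\lambda^{-d}$ of them. Lemma \ref{l:match}, Lemma \ref{l:level}(iii) and \eqref{e:overlap} give
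\[
\EE[\Gamma_t1_{\mathcal E}]\le C\Big(\delta^2+\|F-f^*\|^2_{\Omega_{\rho'}}+\frac{\sigma^2\log n}n\big(\lambda_t^{s/2-d}t^{-s/2}+t^{-s}\big)\Big).
\]
Up to constants, $\lambda_t^{s/2-d}t^{-s/2}$ is a power function of $t$, so it is largest at an endpoint of $[h,\ell]$. At $t=h$ it is of order $h^{-\dc}$. At $t=\ell$ it is at most $\ell^{-d}\le Ch^{-\ds}$, because $\lambda_t\ge\ell$. Also $t^{-s}\le h^{-s}$. By \eqref{e:h},
\begin{equation}\label{e:Gamma}
\EE[\Gamma_t1_{\mathcal E}]\le C\|F-f^*\|^2_{\Omega_{\rho'}}+C\delta^2\log n .
\end{equation}

\emph{A good candidate.} For each cube $I$ of Step 3, let $u_I$ be the candidate \eqref{e:candidate} with $P=P_I:=[\Phi]_I$ and with $\tilde a_k$ the rounded coefficients from \eqref{e:expansion}. All its anchors are true anchors. On $I$ we have $|P_I-\Phi|\le C\ell^\alpha$, so $|g\circ P_I-f^*|\le C\ell^{\alpha(\beta\wedge1)}\le C\delta$. By \eqref{e:coef}, the scales below $h$ contribute at most $C\delta$ to \eqref{e:expansion}. Hence, for $x\in I$,
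\[
|u_I(x)-f^*(x)|\le C\delta+\sum_{t\in\mathcal T}\sum_b\big|\hat c_b^{\,a(I,P_I,t)}-c_b(g)\big|\,|\psi_b(P_I(x))| .
\]
At each scale only boundedly many terms are nonzero, and a nonzero term has $|\Phi(x)-u_b|\le Ct$. By Lemma \ref{l:level}(i), the points of a target $Q$ with this property have volume at most $C\lambda^d/m$. Square the last display, use $|\mathcal T|\le C\log n$, integrate, and group the cubes $I$ by their anchor at each scale. This gives
\begin{equation}\label{e:good}
\sum_I\|u_I-f^*\|_I^2\le C\delta^2+C\log n\sum_{t\in\mathcal T}\Gamma_t .
\end{equation}

\emph{The selected candidate.} Condition on the first two parts of the sample. The test functions of Step 3 are polynomially many and have norm at most one. With probability at least $1-1/n$, all of them satisfy $|\hat\Lambda(\phi)-\int F\phi|\le\zeta:=C\sigma\sqrt{\log n/n}$. Then $S(u_I)\le\zeta+\|u_I-F\|_I$. If $\hat u_I$ is the selected candidate, the test function formed from $\hat u_I$ and $u_I$ shows that
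\[
\|\hat u_I-u_I\|_I\le1/n+S(\hat u_I)+S(u_I)\le3\zeta+2\|u_I-F\|_I .
\]
There are at most $\ell^{-d}$ cubes $I$, and $\ell^{-d}\zeta^2\le C\delta^2\log n$. Summing over $I$,
\[
\|\hat F-f^*\|^2_{\Omega_\rho}\le C\sum_I\|u_I-f^*\|_I^2+C\|F-f^*\|^2_{\Omega_{\rho'}}+C\delta^2\log n .
\]
Since $|\hat F|$ and $|f^*|$ are at most $L$, the two exceptional events contribute at most $C/n\le C\delta^2$ to the expectation. Now apply \eqref{e:good} and \eqref{e:Gamma}.
\end{proof}

\subsection{Proofs of Theorem \ref{t:main} and Corollary \ref{c:minimax}}\label{sec:proof-main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $k=d+3$ and split the data into $k+1$ equal parts. From the first part compute a histogram $\hat p$ with cells of side of order $n^{-1/(d+2)}$, truncated to $[1/L,L]$. By Bernstein's inequality and the Lipschitz condition, $\|p/\hat p-1\|_\infty\le n^{-1/k}$ with probability at least $1-1/n$, for large $n$.

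Start from $f_0=0$. At stage $i=1,\dots,k$, take a fresh part of the data and replace each observation, with equal probabilities, by
\[
\Big(X,\ \frac{2(Y-f_{i-1}(X))}{\hat p(X)}\Big)\qquad\text{or}\qquad\big(U,\ 2f_{i-1}(U)\big),
\]
where $U$ is an independent uniform point of $\Omega$. Given the past, this is a weighted sample for
\[
F_i=f_{i-1}+(f-f_{i-1})\,p/\hat p=f+(f-f_{i-1})(p/\hat p-1).
\]
Let $f_i$ be the estimator of Proposition \ref{p:core} with margins $\rho_{i-1}<\rho_i$, where $\rho_i=i\rho/k$, extended by zero outside $\Omega_{\rho_i}$. Put $e_i=\EE\|f_i-f\|^2_{\Omega_{\rho_i}}$. For any $f^*\in\FF$, the proposition and the triangle inequality give
\[
e_i\le Cn^{-2/k}\log^2n\;e_{i-1}+C\log^2n\,\|f-f^*\|_\Omega^2+C\delta^2\log^3n .
\]
For large $n$ the coefficient of $e_{i-1}$ is at most $n^{-1/k}$. After $k$ stages the initial error $e_0\le L^2$ contributes at most $L^2/n\le L^2\delta^2$. Take $\hat f_n=f_k$.
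\end{proof}

\begin{proof}[Proof of Corollary \ref{c:minimax}]
If $\beta\ge2$, then $\dc<\frac12(s+2d/\alpha)\le\ds$. So $D=\ds$, and Theorem \ref{t:main} gives the upper bound.

For the lower bound, take uniform design and Gaussian noise. The minimax risk over a H\"older ball of smoothness $\gamma$ in $k$ variables is at least $c(\sigma^2/n)^{2\gamma/(2\gamma+k)}$ \cite{Stone,Tsybakov}. The choice $\Phi(x)=x'$ embeds such a ball in $\FF$ with $(\gamma,k)=(\beta,s)$. Next let $g(u)=cu_1$ on $[-1,2]^s$ and $\Phi(x)=x'+\phi(x)e_1$, where $e_1$ is the first basis vector and $\phi$ ranges over a small ball of $\mathcal C^\alpha$. This embeds a translate of such a ball with $(\gamma,k)=(\alpha,d)$.
\end{proof}

\appendix

\section{Proofs}

The auxiliary notation of Sections \ref{sec:setting} and \ref{sec:proofs} is not used here, and some letters are reassigned.

\subsection{Proof of Theorem \ref{t:hard}}

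We turn a hypergraph into a regression sample. Part of the clique encodes the local slopes of $\Phi$, and the rest encodes the frequencies of $g$. A smooth map cannot have unrelated slopes on neighboring cubes. We therefore build the slope one digit at a time across many spatial scales, with one vertex of each hyperedge for each scale.

Fix a large integer $W$, put $H=W^2$, and let $r\to\infty$ through even integers. Write $a\lessapprox b$ if $a\le r^{CW}b$ for all large $r$, where $C$ does not depend on $W$. Write $a\approx b$ if this holds in both directions. Constants depending on $W$, and fixed powers of $\log r$, are $\approx1$. Put
\begin{gather*}
B=\lceil r^{\alpha-1}\rceil\lceil\log r\rceil,\qquad M=r^d\lceil\log r\rceil,\qquad \eta=r^{-\lceil(W+1)\alpha\rceil},\\
\ell=r^{-H-W},\qquad h=\eta\ell B^{-H}\approx r^{-\alpha H}.
\end{gather*}
The assumption on $\alpha$ says that $(\alpha-1)(d-s)\ge d$, so $B^{d-s}\ge M$. Fix a set $\Lambda\subseteq\{0,\dots,B-1\}^{d-s}$ of size $M$.

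\paragraph{The features.} For $1\le j\le H$, let $z_j(x)$ be the point of $r^{-j}\ZZ^d$ nearest to $x$. Let $a_j(x)\in\ZZ_r^d$ be $r^jz_j(x)$ modulo $r$, and put $a(x)=(a_1(x),\dots,a_H(x))$. The functions $z_j$ and $a_j$ jump only where a coordinate of $x$ lies in $\Gamma_j=r^{-j}(\ZZ+\frac12)$. Fix a smooth function $\chi$ that vanishes on $[0,\frac12]$ and equals one on $[1,\infty)$, and put
\[
\chi_j(x)=\prod_{i=1}^d\chi\big(r^{j+W}\mathrm{dist}(x_i,\Gamma_j)\big).
\]
For $\tau\in\Lambda^H$ define
\[
\Phi_\tau(x)=x'+e_1\,\eta\sum_{j=1}^HB^{-j}\chi_j(x)\,\big\langle\tau_j,(x-z_j(x))''\big\rangle .
\]
Given functions $\tau_j^*:\ZZ_r^d\to\Lambda$, define $\Phi^*(x)$ by the same formula with $\tau_j^*(a_j(x))$ in place of $\tau_j$.

The $j$-th term is smooth, since $\chi_j$ vanishes near its jumps. Its derivatives of order $i$ are at most $C\eta B^{1-j}r^{-j}r^{(j+W)i}$. Since $B\ge r^{\alpha-1}$, its $\mathcal C^\alpha$ norm is at most
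\[
C\eta B^{1-j}r^{-j}r^{(j+W)\alpha}\le C\eta Br^{W\alpha}=o(1).
\]
Thus $\Phi^*(x)=x'+o(1)$ in $\mathcal C^\alpha$, and $\Phi^*$ is an admissible feature map for large $r$.

\paragraph{The hypergraph.} The ratio $R=\ell/h$ is an integer. Put $H'=\lfloor(\alpha-1)sH/(2d)\rfloor$. For large $r$ we have $(r^dM)^{H'}\le R^s$, so we can identify $(\ZZ_r^d\times\Lambda)^{H'}$ with a set of frequencies
\[
\Xi\subseteq\ell^{-1}\{R+1,\dots,2R\}^s .
\]
Consider the testing problem of Conjecture \ref{conj} with $q=H+H'$, vertex set $\{1,\dots,q\}\times\ZZ_r^d\times\Lambda$, and blocks $\{(j,a)\}\times\Lambda$. Here $k=qr^d$ and $N=kM$, so $k=o(\sqrt N)$. A planted clique is a family of functions $\tau_j^*:\ZZ_r^d\to\Lambda$, $j\le q$.

We use only the $q$-sets with one vertex for each $j$. They are indexed by
\[
\iota=(a,\tau,\omega)\in(\ZZ_r^d)^H\times\Lambda^H\times\Xi .
\]
Such a set lies in the clique exactly when $\tau_j=\tau_j^*(a_j)$ for all $j\le H$ and $\omega\in U$. Here $U\subseteq\Xi$ has size $r^{dH'}$ and is determined by the last $H'$ functions $\tau_j^*$. Put $K=r^{dH}$. Then
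\begin{equation}\label{e:energy}
K\approx h^{-d/\alpha},\qquad |U|\approx h^{-\frac s2(1-\frac1\alpha)},\qquad K|U|\approx h^{-\dc}.
\end{equation}
Draw independent uniform signs $\varsigma_\omega$, and define
\[
\psi_\iota(x)=\varsigma_\omega\,1\{a(x)=a\}\cos\big(2\pi\langle\omega,\Phi_\tau(x)\rangle\big).
\]
The sum of $\psi_\iota$ over the indices lying in the clique is $G\circ\Phi^*$, where
\[
G(u)=\sum_{\omega\in U}\varsigma_\omega\cos(2\pi\langle\omega,u\rangle).
\]

\begin{lemma}\label{l:frame}
For all real vectors $(y_\iota)$ we have $\|\sum_\iota y_\iota\psi_\iota\|_\Omega^2\lessapprox K^{-1}\sum_\iota y_\iota^2$.
\end{lemma}

\begin{proof}
We use the following standard inequality. If frequencies $\xi\in\RR^d$ are $1/\ell$-separated in the maximum norm and $E$ is a cube of side $2\ell$, then
\begin{equation}\label{e:sieve}
\int_E\Big|\sum_\xi y_\xi e^{2\pi i\langle\xi,x\rangle}\Big|^2\dint x\le C\ell^d\sum_\xi|y_\xi|^2 .
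\end{equation}
To prove it, majorize $1_E$ by a nonnegative function of integral $C\ell^d$ whose Fourier transform is supported in $(-1/\ell,1/\ell)^d$, and expand the square.

Let $Q$ be an open cube of the grid $\ell\ZZ^d$. All $z_j$ are constant on $Q$. Each set $\{\mathrm{dist}(x_i,\Gamma_j)<r^{-j-W}\}$ either contains $Q$ or is disjoint from it. Call $j$ \emph{bad} if such a set contains $Q$ for some $i$. For all other $j$ we have $\chi_j=1$ on $Q$.

Since $r$ is even, $\mathrm{dist}(\Gamma_j,\Gamma_{j'})=r^{-j'}/2$ for $j<j'$. If both levels are bad through the same coordinate, then $r^{-j'}/2<2r^{-j-W}$, which forces $j'\ge j+W$. Hence at most $dH/W=dW$ levels are bad.

Fix the values of $\tau_j$ at the bad levels. There are at most $M^{dW}\approx1$ ways to do so. On $Q$ we then have
\[
\Phi_\tau(x)=\Psi(x)+e_1\big(\langle v_\tau,x''\rangle+b_\tau\big),\qquad v_\tau=\eta\sum_{j\text{ not bad}}B^{-j}\tau_j,
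\]
where $b_\tau$ is a constant and $\Psi$ does not depend on the remaining $\tau_j$. The map $x\mapsto(\Psi(x),x'')$ is within $o(1)$ of the identity in $\mathcal C^1$. It maps $Q$ injectively, with Jacobian at least $1/2$, into a cube of side $2\ell$.

In these coordinates, each $\psi_\iota$ that does not vanish on $Q$ is the real part of a unimodular multiple of the exponential with frequency $(\omega,\omega_1v_\tau)$. Distinct $\omega$ are $1/\ell$-separated. Distinct $\tau$ give vectors $v_\tau$ that are $\eta B^{-H}$-separated, by uniqueness of expansions in base $B$, and $\omega_1\eta B^{-H}\ge1/\ell$. So \eqref{e:sieve} applies. The Cauchy--Schwarz inequality over the choices at the bad levels now gives
\[
\Big\|\sum_\iota y_\iota\psi_\iota\Big\|_Q^2\lessapprox\mathrm{vol}(Q)\sum_{\tau,\omega}y_{(a(Q),\tau,\omega)}^2 .
\]
It remains to bound the volume of $\{x\in\Omega:a(x)=a\}$. Each coordinate of $rz_1$ takes $r+1$ consecutive values, and so does each coordinate of $r^{j+1}z_{j+1}$ once $z_j$ is given. Thus $a$ determines $z_H$ up to $2^{dH}$ choices, and the volume is at most $2^{dH}/K$. Summing over $Q$ proves the lemma.
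\end{proof}

\paragraph{The regression sample.} Let $n$ be the least integer with $n/\sigma^2=n^{1-\kappa}\ge K|U|h^{-2\beta}$. It is polynomial in $r$. By \eqref{e:energy} and the assumption on $\kappa$,
\begin{equation}\label{e:n}
(\sigma^2/n)^{\frac{2\beta}{2\beta+\dc}}\approx h^{2\beta},\qquad (K|U|)^2\approx h^{-2\dc}\lessapprox n .
\end{equation}

We first convert the hyperedge indicators to Gaussian variables, using the rejection kernel of \cite{MaWu,BBH}. Put $\theta=1/\log r$ and let $\gamma$ be the standard normal density. If hyperedge $\iota$ is present, draw $Z_\iota\sim N(\theta,1)$. Otherwise draw $Z_\iota$, by rejection sampling, from the density proportional to $(2\gamma(z)-\gamma(z-\theta))_+$. The discarded negative part is supported on $z>(\log2)/\theta$ and has mass at most $e^{-c\log^2r}$. Hence, up to $o(1)$ in total variation, the $Z_\iota$ are independent normal variables of variance one, with mean $\theta$ on the clique and mean zero elsewhere.

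Next draw $X_1,\dots,X_{2n}$ uniformly from $\Omega$, and let $\mathbf A$ be the matrix with entries $\psi_\iota(X_i)$. Its rows have squared norm at most $b:=M^H|\Xi|\approx K|U|^2$. By Lemma \ref{l:frame}, $\mu:=\|\EE\mathbf A^T\mathbf A\|\lessapprox n/K$, where the expectation is over the design. The matrix Chernoff inequality \cite{Tropp} states that, for $x\ge2e\mu$, the probability that $\|\mathbf A\|^2\ge x$ is at most $2^{-x/b}$ times the number of columns. By \eqref{e:n} we have $b\lessapprox n/K$. So there is $C_1\ge1$, independent of $W$, such that with probability $1-o(1)$,
\[
\zeta\|\mathbf A\|\le\sigma,\qquad\text{where}\quad\zeta^2=r^{-C_1W}\sigma^2K/n .
\]
On this event put
\[
(Y_1,\dots,Y_{2n})^T=\zeta\mathbf AZ+(\sigma^2I-\zeta^2\mathbf A\mathbf A^T)^{1/2}Z',
\]
where $Z'$ is an independent standard Gaussian vector. Condition on the clique and the signs. Up to $o(1)$ in total variation, the pairs $(X_i,Y_i)$ form an i.i.d.\ regression sample with uniform design and $N(0,\sigma^2)$ noise. The regression function is zero under the null hypothesis, and is $f=g\circ\Phi^*$ with $g=\zeta\theta G$ under the planted hypothesis.

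\paragraph{The planted function.} The function $G$ is $\ell$-periodic and its frequencies are at most $C/h$. Hoeffding's inequality on a grid of polynomial size shows that $\|G\|_\infty\le\sqrt{|U|}\log r$ with probability $1-o(1)$. Since $\zeta^2|U|\le r^{-C_1W}h^{2\beta}$, we then have $\|g\|_\infty=o(h^\beta)$. Bernstein's inequality for trigonometric polynomials gives $\|g\|_{\mathcal C^\beta}=o(1)$, so $f\in\FF$.

The mean of $G^2$ over a period is $|U|/2$, and the map $x\mapsto(\Phi^*(x),x'')$ is within $o(1)$ of the identity in $\mathcal C^1$. Therefore
\begin{equation}\label{e:signal}
\|f\|^2_{\Omega_\rho}\ge c\,\zeta^2\theta^2|U|\approx h^{2\beta}.
\end{equation}

\paragraph{The test.} Suppose that a polynomial-time estimator violates the bound of the theorem for all large $n$. We have $n\ge K=r^{dW^2}$, whereas the factors hidden in $\approx$ are at most $r^{CW}$. By \eqref{e:n} and \eqref{e:signal}, we can fix $W$ so large that, uniformly over the planted functions in $\FF$,
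\[
\mathcal R(\hat f,f)=o\big(\|f\|^2_{\Omega_\rho}\big)\qquad\text{and}\qquad n\|f\|^2_{\Omega_\rho}/\sigma^2\ge r .
\]
Compute $\hat f$ from the first $n$ observations. Let $\hat{\mathbf f}$, $\mathbf f$ and $\mathbf y$ be the vectors of values $\hat f(X_i)$, $f(X_i)$ and $Y_i$ over the indices $i>n$ with $X_i\in\Omega_\rho$. Declare a clique if
\[
\langle\hat{\mathbf f},\mathbf y\rangle>\sigma|\hat{\mathbf f}|\log r .
\]
Under the null hypothesis this has probability $o(1)$. Under the planted hypothesis, Chebyshev's inequality and $|f|\le1$ give $|\mathbf f|^2=(1+o_P(1))\,n\|f\|^2_{\Omega_\rho}$. Markov's inequality gives $|\hat{\mathbf f}-\mathbf f|=o_P(|\mathbf f|)$. So, with probability $1-o(1)$, the statistic $\langle\hat{\mathbf f},\mathbf y\rangle/(\sigma|\hat{\mathbf f}|)$ is conditionally normal with variance one and mean at least $\sqrt r/2$. Both error probabilities tend to zero and the test runs in time polynomial in $N$. This contradicts Conjecture \ref{conj}. \qed

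\subsection{Proof of Corollary \ref{c:sharp}}

Suppose first that $\dc\le\ds$. Since $\dc>d/\alpha$, either $D=s$, or $\beta>1$ and $D=\beta d/\alpha$. Parts (i) and (ii) then follow from the unconditional lower bounds in the proof of Corollary \ref{c:minimax}.

Now suppose that $\dc>\ds$. We check that $\beta\ge3/2$ implies the condition on $\alpha$ in Theorem \ref{t:hard}. The inequalities $\dc>3d/(2\alpha)$ and $\dc>s$ read
\[
d<s(\alpha-1)<2(d-s).
\]
Hence $s<d-s$, and $(d-s)(\alpha-1)>d$. This proves (i). Under the same hypotheses $\dc<\frac23\dc+\frac s2$. If $s\le2$, this gives $\dc<3\le2\beta$, so $\kappa=0$ is allowed. This proves (ii).

For (iii), choose $d\ge3$ with $d>1/(2-\beta)$, and put $\alpha=\beta d$. Then $\alpha\ge1+d/(d-1)$ and $\ds=1$, while
\[
\dc=\frac1\beta+\frac12-\frac1{2\beta d}\in(1,2\beta].
\]
Compare Theorem \ref{t:hard} for $\kappa=0$ with the minimax rate \eqref{e:minimax} of \cite{SH}. \qed

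\subsection{Proof of Theorem \ref{t:forest}}

We first show that there is a constant $A=A(d)$ with the following property. If a real polynomial $P$ of degree at most two has oscillation at least $A$ on a convex body, then the average of $\cos P$ over that body is at most $1/4$.

Suppose not, and take bodies $E_k$ and polynomials $P_k$ that violate this with oscillations tending to infinity. By John's theorem, after an affine map each $E_k$ lies between the centered balls of radii $1$ and $d$. By Blaschke's selection theorem, we may assume that $1_{E_k}$ converges in $L^1$. The largest nonconstant coefficient of $P_k$ tends to infinity in absolute value. By van der Corput's lemma \cite[Chapter VIII]{Stein}, $\int\phi e^{iP_k}\to0$ for every smooth compactly supported $\phi$, and hence for every $\phi\in L^1$. This is a contradiction.

Let $\Phi_i(x)=x_i$ for $2\le i\le s$. Put
\[
\Phi_1(x)=x_1+\frac{|x''|^2}{2d},\quad\nu=\frac{d+s}2,\qquad\text{or}\qquad\Phi_1(x)=x_1+\frac1d\sum_{i>s}x_i,\quad\nu=d,
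\]
in the convex and the axis-aligned case respectively. Let $h=(\sigma^2/n)^{1/(2\beta+\nu)}$, $a=ch^\beta$, and
\[
f(x)=a\sum_{i=1}^s\cos(\Phi_i(x)/h).
\]
For small $c$ we have $f\in\FF$. For fixed $x''$, the map $\Phi$ is a translation of $x'$. Hence the set $G=\{x\in\Omega_\rho:f(x)\ge a(s-1/4)\}$ has volume bounded below by a positive constant.

Call a cell \emph{small} if every $\Phi_i$ has oscillation less than $Ah$ on it. On any other cell of positive volume, the average of $f$ is at most $a(s-3/4)$. We claim that all small cells containing a point $x$ lie in one set $E_x$ of volume at most $Ch^\nu$. For boxes, all sides of a small cell are at most $Ch$. In the convex case, any point $z$ of such a cell satisfies
\[
\frac{|x''-z''|^2}{4d}=\Phi_1(x)+\Phi_1(z)-2\Phi_1\Big(\frac{x+z}2\Big)\le2Ah .
\]
So we may take $E_x=\{z:|z''-x''|\le C\sqrt h,\ |\Phi(z)-\Phi(x)|\le Ch\}$.

Condition on the partitions, and fix $x\in G$ outside the cells of volume zero. Write $\hat f(x)=\sum_iw_iY_i$, with weights $w_i\ge0$ depending on the design. Put $S=\sum_iw_i1\{X_i\in E_x\}$. By honesty, the expected prediction of a tree is the average of $f$ over the cell of $x$, multiplied by the probability that this cell is nonempty. Separating the small cells from the others gives
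\[
\EE\hat f(x)\le a(s-3/4)+as\,\EE S .
\]
If $\EE S\le1/(4s)$, the bias at $x$ is at least $a/4$. Otherwise, the Cauchy--Schwarz inequality gives $(\EE S)^2\le n\,\mathrm{vol}(E_x)\,\EE\sum_iw_i^2$, and therefore
\[
\EE(\hat f(x)-f(x))^2\ge\sigma^2\,\EE\sum_iw_i^2\ge\frac{c\,\sigma^2}{nh^\nu}.
\]
In both cases the mean squared error at $x$ is at least $ch^{2\beta}$. Integrating over $G$ and averaging over the partitions completes the proof. \qed

\end{document}
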